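\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\B}{{\mathbb B}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Convergence of central lifts]{Central lifts and infinite Redheffer
products: almost everywhere convergence and the nonlinear Carleson conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A solution of a commutant lifting problem can be built by prescribing one
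moment at a time and taking the central lift at each stage. We prove that
this process converges almost everywhere on the circle whenever the free
parameter has finite entropy. The associated maximal function satisfies
weak-type, $L^p$ and exponential estimates, with constants independent of the
coefficient spaces, which may be infinite-dimensional. The scalar weak-type
estimate is the nonlinear Carleson conjecture of Muscalu, Tao and Thiele. We
give applications to orthogonal polynomials, to Dirac systems with
square-integrable matrix potentials, and to the Nehari problem. The main tool
is an exact formula for the entropy lost when a block is removed from a
Redheffer product.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

The symbols of the solutions of a commutant lifting problem are the values of
a Redheffer linear-fractional map
\begin{equation}\label{redheffer}
 \omega\longmapsto s_0+s_2(I-\omega s)^{-1}\omega s_1
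\end{equation}
on a free Schur-class parameter $\omega$; see \cite{FF,BK}. The choice
$\omega=0$ gives the central lift. Any other lift is approached by
prescribing further moments one at a time and taking the central lift at each
stage \cite{ACF,FF}. On the level of the parameter this is Schur's algorithm.
The same algorithm is the constructive side of the inverse problem studied by
Ball and Kheifets \cite{BK}: applied to a candidate for the coefficient
matrix of a Nehari problem, it produces true coefficient matrices which
approximate the candidate. The Hilbert-space theory describes these
approximations in the mean. We ask what happens at individual points of the
circle.

Fix two separable Hilbert spaces, and let $\B$ be the set of Hilbert--Schmidt
operators $X$ from the first to the second with operator norm $\|X\|<1$.
Schatten norms are denoted by $\|X\|_p$. For $X,Y\in\B$ put
\begin{equation}\label{def-d}
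 \ell(X)=-\log\det(I-X^*X),\qquad
 d(X,Y)^2=\ell(X)+\ell(Y)+2\log|\det(I-Y^*X)|,
\end{equation}
and put $\ell(X)=\infty$ for contractions outside $\B$. We shall see that $d$
is a metric and that $d(X,Y)\ge\|X-Y\|_2$. For $\gamma\in\B$ the Redheffer
map of the Julia colligation of $\gamma$ is
\[
 \cR_\gamma(X)=\gamma+D_{\gamma^*}X(I+\gamma^*X)^{-1}D_\gamma,\qquad
 D_\gamma=(I-\gamma^*\gamma)^{1/2}.
\]
Let $m$ be normalized Lebesgue measure on $\T$. A Schur-class function
$\omega$ has {\em finite entropy} if $\int\ell(\omega)\,dm<\infty$. In the
scalar case this is the Szeg\H{o} condition $\log(1-|\omega|^2)\in L^1$.
Schur's algorithm
\begin{equation}\label{schur}
 f_0=\omega,\qquad \gamma_n=f_n(0),\qquad
 f_n(z)=\cR_{\gamma_n}(zf_{n+1}(z))
\end{equation}
assigns to such a function its {\em choice sequence}
$\gamma_0,\gamma_1,\dots$ in $\B$. Let $\omega_n$ be the function with choice
sequence $\gamma_0,\dots,\gamma_{n-1},0,0,\dots$; thus $\omega_0=0$. It is
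the central solution of the interpolation problem whose data are the first
$n$ Taylor coefficients of $\omega$.

\begin{problem}[\textbf{Convergence Problem}]\label{P:main}
Given $\omega$ of finite entropy, decide whether $\omega_n\to\omega$ almost
everywhere on $\T$, and estimate the maximal function
\[
 \cC\omega(\zeta)=\sup_{n\ge0}\,d(\omega_n(\zeta),\omega(\zeta))^2 .
\]
\end{problem}

Note that $\sup_n\ell(\omega_n)\le4\,\cC\omega$. Our main result solves this
problem.

\begin{theorem}\label{T:main}
Let $\omega$ be an operator-valued Schur-class function of finite entropy.
Then the following hold, with constants independent of $\omega$ and of the
coefficient spaces.
\begin{enumerate}
\item $d(\omega_n(\zeta),\omega(\zeta))\to0$ for almost every $\zeta\in\T$.
\item $m\{\cC\omega>\lambda\}\le C\lambda^{-1}\int\ell(\omega)\,dm$ for all
$\lambda>0$.
\item $\|\cC\omega\|_{L^p}\le C_p\|\ell(\omega)\|_{L^p}$ for $1<p<\infty$.
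\item If $\ell(\omega)\le\lambda$ a.e., then
$m\{\cC\omega>t\lambda\}\le Ce^{-c\sqrt t}$ for all $t>0$.
\end{enumerate}
\end{theorem}

If $\omega=\varepsilon\phi$ with $\phi$ a scalar polynomial, then
$\omega_n/\varepsilon$ tends to the $n$-th partial sum of $\phi$ as
$\varepsilon\to0$. Hence Theorem \ref{T:main} contains Carleson's theorem
\cite{Car}, and Hunt's theorem \cite{Hunt} for exponents above $2$. Neither
is used in the proof.

The scalar case of Problem \ref{P:main} has been studied in the languages of
orthogonal polynomials and of the nonlinear Fourier transform \cite{Sim,TT}.
Convergence in measure is part of Khrushchev's theory \cite{Khr}. The method
of Christ and Kiselev \cite{CK} gives almost everywhere convergence when
$(\gamma_n)\in\ell^p$ with $p<2$, whereas finite entropy means $p=2$.
Statement (2), in its continuous form, was conjectured by Muscalu, Tao and
Thiele. They proved it for a Cantor group model \cite{MTT1} and showed that
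it cannot be obtained by estimating the multilinear expansion term by term
\cite{MTT2}. Bessonov and Denisov \cite{BD} related pointwise convergence to
the zeros of orthogonal polynomials. The qualitative statement for real
scalar potentials is the subject of Poltoratski's paper \cite{Pol}, whose
method gives no maximal estimate. There is also a stronger form of the
conjecture which includes the argument of the transmission coefficient. For
its failure see \cite{Den}; Theorem \ref{T:main} says nothing about this
argument.

Our approach is to run the Redheffer product in both directions. The future
of the choice sequence defines a holomorphic function and its past an
antiholomorphic one. Together they assign a {\em local entropy} to each block
of indices and each point of the disk. Where the local entropy is large, a
slightly longer block can be removed so that the total entropy of the
remaining pieces drops by a definite amount. The total entropy is a
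nonnegative harmonic function, so this can happen only a few times along a
Brownian path. This replaces the almost orthogonality of wave packets in the
linear theory. The function $d^2$ is Calabi's diastasis \cite{Cal}. The
scalar one-sided case of our sum rule is due to Bessonov and Denisov
\cite{BD}. The way the estimates are assembled in Section \ref{S:proof}
follows Carleson \cite{Car} and Hunt \cite{Hunt}.

Section \ref{S:geometry} collects the properties of $d$. Section
\ref{S:entropy} introduces the local entropy, and Section \ref{S:excision}
shows how to remove a block. Section \ref{S:packing} counts the places where
the local entropy is large, and Section \ref{S:osc} controls the Schur
iterates where it is small. Theorem \ref{T:main} is proved in Section
\ref{S:proof}. Section \ref{S:appl} applies it to lifts, orthogonal
polynomials and Dirac systems, and Section \ref{S:Nehari} to the Nehari
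problem. The letters $C,c$ denote positive absolute constants.

\section{Calculus of elementary Redheffer maps}\label{S:geometry}

The map $\cR_\gamma$ is a holomorphic bijection of $\B$ with inverse
$\cR_{-\gamma}$, and it satisfies the standard identity
\begin{equation}\label{moebius}
 I-\cR_\gamma(Y)^*\cR_\gamma(X)
 =D_\gamma(I+Y^*\gamma)^{-1}(I-Y^*X)(I+\gamma^*X)^{-1}D_\gamma .
\end{equation}
Each factor here differs from $I$ by a trace-class operator. Expanding the
logarithms in \eqref{def-d} gives
\begin{equation}\label{series}
 d(X,Y)^2=\sum_{k\ge1}\frac1k\Bigl(\|X\|_{2k}^{2k}+\|Y\|_{2k}^{2k}
 -2\operatorname{Re}\tr(Y^*X)^k\Bigr).
\end{equation}
In particular $\ell(X)=d(X,0)^2=\sum_k k^{-1}\|X\|_{2k}^{2k}$ is convex.

\begin{lemma}\label{L:geometry}
\begin{enumerate}
\item $d$ is a complete metric on $\B$, and $d(X,Y)\ge\|X-Y\|_2$. The maps
$\cR_\gamma$ and $X\mapsto\zeta X$, $|\zeta|=1$, are isometries.
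\item $d(zX,zY)\le|z|\,d(X,Y)$ for $|z|\le1$.
\item For $0\le\rho\le1$,
\[
 d(\rho X,Y)^2\le(2-\rho)\,d(X,Y)^2+4\bigl(\ell(X)-\ell(\rho X)\bigr).
\]
\item Let $F$ be holomorphic and $G$ antiholomorphic on a plane domain, with
values in $\B$. Then $\ell(F)$ and $\ell(G)$ are subharmonic, and
$d(F,G)^2-\ell(F)-\ell(G)$ is harmonic.
\end{enumerate}
\end{lemma}

\begin{proof}
By H\"older's inequality $|\tr(Y^*X)^k|\le\|X\|_{2k}^k\|Y\|_{2k}^k$. So every
term of \eqref{series} is nonnegative, and the first is $\|X-Y\|_2^2$. This
gives the lower bound in (1), and it gives (2). Invariance under $\cR_\gamma$
follows by taking determinants in \eqref{moebius}. Minkowski's inequality
yields
\[
 d(X,Y)\le\Bigl(\sum_k k^{-1}(\|X\|_{2k}^k+\|Y\|_{2k}^k)^2\Bigr)^{1/2}
 \le d(X,0)+d(0,Y),
\]
and by invariance $0$ can be replaced by any point. A $d$-Cauchy sequence
converges in the Hilbert--Schmidt norm. Its limit is in $\B$ because $\ell$
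is bounded along it, and $d$ is continuous in that norm. This proves (1).

For (3) put
$\alpha=\ell(X)-\ell(\rho X)=\sum_j j^{-1}(1-\rho^{2j})\|X\|_{2j}^{2j}$. By
\eqref{series},
\[
 d(\rho X,Y)^2-d(X,Y)^2=-\alpha
 +2\sum_{k\ge1}\frac{1-\rho^k}{k}\operatorname{Re}\tr(Y^*X)^k .
\]
We have $|\tr(Y^*X)^k|\le\|X\|_k^k$ for $k\ge2$, and both $\|X\|_k^k$ and
$(1-\rho^k)/k$ are nonincreasing in $k$. Grouping $k=2j$ with $k=2j+1$, we
see that the terms with $k\ge2$ contribute at most $2\alpha$. The term $k=1$
contributes at most
\[
 2(1-\rho)\|X\|_2\|Y\|_2\le(1-\rho)\bigl(3\|X\|_2^2+\|X-Y\|_2^2\bigr)
 \le3\alpha+(1-\rho)\,d(X,Y)^2 .
\]
This proves (3). Statement (4) holds because $\ell$ is convex and
$\det(I-G^*F)$ is holomorphic without zeros.
\end{proof}

\section{Two-sided products and local entropy}\label{S:entropy}

In Sections \ref{S:entropy}--\ref{S:osc} we fix a sequence
$(\gamma_k)_{k\in\Z}$ in $\B$ with finitely many nonzero terms. We use the
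variable $w=x+iy$, $y\ge0$, and always write $z=e^{iw}$. The Poisson integral
at $w$ of a function $\phi$ on the real line is $\sP_w[\phi]$.

For integers $u\le v$ define maps of $\B$ into itself by
\[
 T^{v,v}_wX=X,\qquad T^{u,v}_wX=\cR_{\gamma_u}\bigl(z\,T^{u+1,v}_wX\bigr).
\]
They are bijective isometries when $w$ is real. Define $f_n(w)$ and $g_n(w)$
by
\begin{align*}
 f_n&=\cR_{\gamma_n}(zf_{n+1}), & f_n&=0\quad\text{for }n\gg0,\\
 g_{n+1}&=\bar z\,\cR_{-\gamma_n}(g_n), & g_n&=0\quad\text{for }n\ll0 .
\end{align*}
Thus $f_n$ is holomorphic, $g_n$ is antiholomorphic, and both are continuous
functions of $z$ on the closed disk. Put
\[
 \sigma_n=d(f_n,g_n)^2,\qquad \alpha_n=\ell(f_n)-\ell(zf_n),\qquad
 \beta_n=\ell(g_n/\bar z)-\ell(g_n).
\]
Lemma \ref{L:geometry}(2) gives
\begin{equation}\label{alpha-lower}
 \alpha_n\ge(1-|z|^2)\,\ell(f_n),\qquad \beta_n\ge(1-|z|^2)\,\ell(g_n).
\end{equation}

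The {\em entropy} of an interval $J=[u,v)$ of integers is the bounded
nonnegative harmonic function
\[
 H_J(w)=\sP_w\bigl[\,t\mapsto\ell(T^{u,v}_t0)\,\bigr].
\]
It does not change when zero terms are appended at either end. It is therefore
defined for infinite intervals as well, and we write $H=H_\Z$. The
{\em local entropy} of the block $[u,v)$ is
\begin{equation}\label{def-E}
 E(w;u,v)=\sP_w\bigl[\,t\mapsto d\bigl(T^{u,v}_tf_v(w),\,g_u(w)\bigr)^2\,\bigr].
\end{equation}

\begin{theorem}\label{T:sumrule}
For $u\le n\le v$ and $y>0$,
\begin{equation}\label{sumrule}
 E(w;u,v)=\sum_{u<k\le n}\beta_k+\sigma_n+\sum_{n<k\le v}\alpha_k .
\end{equation}
Moreover,
\begin{equation}\label{cut}
 H-H_{(-\infty,u)}-H_{[v,\infty)}=E(w;u,v)-\ell(g_u)-\ell(f_v).
\end{equation}
\end{theorem}

\begin{proof}
Fix $X,Y\in\B$ and put $X_k=T^{k,v}_wX$. The function
\[
 w\longmapsto d(X_u,Y)^2+\sum_{u<k\le v}\bigl(\ell(X_k)-\ell(zX_k)\bigr)
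\]
can be rewritten as
\[
 \bigl(d(X_u,Y)^2-\ell(X_u)\bigr)
 +\sum_{u\le k<v}\bigl(d(zX_{k+1},-\gamma_k)^2-\ell(zX_{k+1})\bigr)+\ell(X).
\]
It is bounded, and it is harmonic by Lemma \ref{L:geometry}(4). Its value at
a real point $t$ is $d(T^{u,v}_tX,Y)^2$. Represent it at a point $w$ by its
Poisson integral, and then choose $X=f_v(w)$, $Y=g_u(w)$. This gives
\eqref{sumrule} for $n=u$.

Next, $\sigma_{k-1}=d(zf_k,g_k/\bar z)^2$ by invariance. The determinant in
\eqref{def-d} is the same for the pairs $(zf_k,g_k/\bar z)$ and $(f_k,g_k)$.
Hence $\sigma_k-\sigma_{k-1}=\alpha_k-\beta_k$, and \eqref{sumrule} follows
for every $n$.

If $[u,v)$ contains the support of $\gamma$, then $g_u=f_v=0$ and $E=H$.
Therefore
\begin{equation}\label{total}
 H=\sum_{k\le n}\beta_k+\sigma_n+\sum_{k>n}\alpha_k\qquad(n\in\Z).
\end{equation}
Apply this to the restriction of $\gamma$ to $[v,\infty)$ with $n=v$, and to
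its restriction to $(-\infty,u)$ with $n=u$. We get
\[
 H_{[v,\infty)}=\ell(f_v)+\sum_{k>v}\alpha_k,\qquad
 H_{(-\infty,u)}=\ell(g_u)+\sum_{k\le u}\beta_k .
\]
Subtracting these from \eqref{total} proves \eqref{cut}.
\end{proof}

\begin{corollary}\label{C:E}
Let $u\le n\le v$ and $w=x+iy$, $y>0$.
\begin{enumerate}
\item $E(w;u,v)$ is continuous and subharmonic in $w$, and it increases with
the block. Also $\sigma_n\le E\le H$, $\sum_k\alpha_k\le H$ and
$\sum_k\beta_k\le H$.
\item If $(v-u)(1-|z|^2)\ge1/5$, then
$E(w;u,v)\le C\sum_{u<k\le v}(\alpha_k+\beta_k)$.
\item $d\bigl(f_u(w),T^{u,v}_xf_v(w)\bigr)^2\le4e^{(v-u)y}E(w;u,v)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Subharmonicity follows from \eqref{cut}, and the rest of (1) from
\eqref{sumrule} and \eqref{total}. By \eqref{alpha-lower},
\[
 \sigma_n\le2\ell(f_n)+2\ell(g_n)\le2(\alpha_n+\beta_n)/(1-|z|^2).
\]
Averaging \eqref{sumrule} over $u<n\le v$ now gives (2). For (3) let
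$\Delta_k=d(f_k(w),T_x^{k,v}f_v(w))^2$, so that $\Delta_v=0$. By invariance
and Lemma \ref{L:geometry}(3),
\[
 \Delta_{k-1}=d\bigl(e^{-y}f_k(w),T^{k,v}_xf_v(w)\bigr)^2
 \le(1+y)\Delta_k+4\alpha_k .
\]
Iterate this inequality and use \eqref{sumrule}.
\end{proof}

\section{Removal of a block}\label{S:excision}

The two negative terms in \eqref{cut} can be much larger than $E$. We show
that they can be absorbed by moving the ends of the block, even after distant
parts of the sequence have been discarded. For $\kappa\ge2$ put
$L(\kappa)=\lceil C_1\log\kappa\rceil$, where $C_1$ is a sufficiently large
absolute constant.

\begin{lemma}\label{L:excision}
Let $N\ge1$ and $n$ be integers, $\delta>0$, $L=L(\kappa)$, and
$\operatorname{Im}w\ge1/(8N)$. Let $J$ be an interval of integers containing
$[n-LN,n+LN]$. Suppose that
\[
 E(w;n-N,n+N)\ge\delta^2,\qquad H(w)+H_J(w)\le3\kappa^2\delta^2 .
\]
Then there is a nonempty block $[u,v)\subset[n-LN,n+LN]$ such that
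\[
 H_J(w)-H_{J\cap(-\infty,u)}(w)-H_{J\cap[v,\infty)}(w)\ge\delta^2/8 .
\]
\end{lemma}

\begin{proof}
All functions are evaluated at $w$, where $1-|z|^2\ge1/(5N)$. A tilde refers
to the sequence which equals $\gamma$ on $J$ and $0$ elsewhere, so
$\widetilde H=H_J$. Put $u_0=n-N$ and $v_0=n+N$.

By \eqref{alpha-lower} and Corollary \ref{C:E}(1),
$\sum_k(\ell(f_k)+\ell(\widetilde f_k))\le15N\kappa^2\delta^2$. Hence
$d(f_k,\widetilde f_k)\le C\kappa\delta$ for some $k$ with
$n+(L-1)N<k\le n+LN$. The map $T^{v_0,k}_w$ is the same for both sequences.
By Lemma \ref{L:geometry}(2),
\[
 d(f_{v_0},\widetilde f_{v_0})\le Ce^{-(L-2)/8}\kappa\delta\le\delta/4 .
\]
In the same way $d(g_{u_0},\widetilde g_{u_0})\le\delta/4$. The maps
$T_t^{u_0,v_0}$ in \eqref{def-E} are isometries and are the same for both
sequences. Minkowski's inequality therefore gives
$\widetilde E(w;u_0,v_0)\ge\delta^2/4$.

For $v\ge v_0$ and $u\le u_0$ put
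\[
 A(v)=\frac{\delta^2}{16}+\sum_{v_0<k\le v}\widetilde\alpha_k,\qquad
 B(u)=\frac{\delta^2}{16}+\sum_{u<k\le u_0}\widetilde\beta_k .
\]
Both are at most $4\kappa^2\delta^2$. If $v>v_0$ and
$\ell(\widetilde f_v)>A(v)$, then \eqref{alpha-lower} gives
$A(v)\ge(1+\frac1{5N})A(v-1)$. This cannot hold for all $v\in(v_0,n+LN]$,
because $(1+\frac1{5N})^{(L-1)N}>64\kappa^2$. So
$\ell(\widetilde f_v)\le A(v)$ for some such $v$. Likewise
$\ell(\widetilde g_u)>B(u)$ implies $B(u-1)\ge(1+\frac1{5N})B(u)$, and so
$\ell(\widetilde g_u)\le B(u)$ for some $u\in(n-LN,u_0]$. By \eqref{sumrule},
\[
 \widetilde E(w;u,v)-\ell(\widetilde g_u)-\ell(\widetilde f_v)
 \ge\widetilde E(w;u_0,v_0)-\delta^2/8\ge\delta^2/8 .
\]
Now apply \eqref{cut} to the restricted sequence.
\end{proof}

\section{A packing theorem}\label{S:packing}

From now on $I$ denotes a half-open dyadic interval of the real line with
length $|I|\le1$ and center $x_I$. Put $N_I=1/|I|$ and $w_I=x_I+i|I|$. With
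$aI$ the closed concentric dilate of $I$ by the factor $a$, let
\[
 Q_I=\bar I\times\bigl[\tfrac{|I|}2,|I|\bigr],\qquad
 Q_I^*=3I\times\bigl[\tfrac{|I|}4,2|I|\bigr],\qquad
 Q_I^{**}=5I\times\bigl[\tfrac{|I|}8,4|I|\bigr].
\]
The {\em size} of a pair $(I,n)$, $n\in\Z$, is
\[
 e(I,n)=\max_{w\in Q_I^*}E(w;n-N_I,n+N_I)^{1/2}.
\]
The sub-mean-value inequality and Corollary \ref{C:E}(2) give
\begin{equation}\label{size-average}
 e(I,n)^2\le\frac C{|I|^2}\iint_{Q_I^{**}}\ \sum_{|k-n|\le N_I}
 (\alpha_k+\beta_k)\,dx\,dy .
\end{equation}
In particular $\sum_ne(I,n)^2<\infty$ for each $I$.

We use Brownian motion in the upper half-plane, stopped on the real line. The
function
\[
 p_I(w)=\frac{|I|\operatorname{Im}w}{|w-\overline{w_I}|^2}
 =\frac14\Bigl(1-\Bigl|\frac{w-w_I}{w-\overline{w_I}}\Bigr|^2\Bigr)
\]
is positive and superharmonic, and $p_I\ge c$ on $Q_I^{**}$. So a path
started at $w$ hits $Q_I^{**}$ with probability at most $Cp_I(w)$. From the
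formula,
\begin{equation}\label{p-bounds}
 p_I(w)\le C\,\sP_w[1_I],\qquad
 \sum_{|I|=r}p_I(w)\le C\,\frac{\operatorname{Im}w}{r}.
\end{equation}
In the other direction, let $K\subset Q_I^{**}$ be a compact set containing a
curve from $Q_I^*$ to $\partial Q_I^{**}$. By Beurling's projection theorem
\cite{GM}, $K$ is hit with probability at least $c$ from every point of
$Q_I^{**}$. Comparison with the Green function with pole $w_I$ outside
$Q_I^{**}$ then gives
\begin{equation}\label{hit}
 \mathbb P_{w_{I_0}}(\text{the path hits }K)\ge c\,|I|/|I_0|
 \qquad(I\subset I_0).
\end{equation}

\begin{theorem}\label{T:packing}
Let $\delta>0$, $\kappa\ge2$ and $L=L(\kappa)$. Let $\cT$ be a family of
pairs with the following properties:
\begin{enumerate}
\item if $(I,n)\in\cT$, then $e(I,n)>\delta$, and $H\le\kappa^2\delta^2$ on
$Q_I^{**}$;
\item if $(I,n)$ and $(I',n')$ are distinct members of $\cT$ and
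$I\subset I'$, then $|n-n'|>4LN_I$.
\end{enumerate}
Then, for every dyadic interval $I_0$,
\[
 \sum_{(I,n)\in\cT,\ I\subset I_0}|I|\le C\kappa^4|I_0| .
\]
\end{theorem}

\begin{proof}
We may assume that $\cT$ is finite. For $P=(I,n)\in\cT$ put
\[
 K_P=\{w\in Q_I^{**}:E(w;n-N_I,n+N_I)\ge\delta^2\},\qquad
 W_P=[n-LN_I,n+LN_I].
\]
By the maximum principle $K_P$ contains a curve from $Q_I^*$ to
$\partial Q_I^{**}$. Say that a path {\em visits} $P$ if it meets $K_P$. Let
$V<\infty$ be the supremum, over all starting points, of the expected number
of pairs visited. By \eqref{hit} it suffices to prove $V\le C\kappa^4$. By
the strong Markov property we need only consider starting points
$w_0\in\bigcup_PK_P$, and at these $H(w_0)\le\kappa^2\delta^2$.

{\em Step 1: conflicts.} Say that $P$ and $P'$ {\em conflict} if
$W_P\cap W_{P'}\ne\emptyset$. Fix $P'=(I',n')$ and start a path at
$w\in K_{P'}$. We claim that the expected number of visited pairs conflicting
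with $P'$ is at most $C\kappa^2$.

A conflicting pair $(I,n)$ with $|I|\le|I'|$ has $|n-n'|\le2LN_I$. By (2),
distinct pairs of this kind have disjoint intervals. By the first bound in
\eqref{p-bounds} they contribute at most $C$.

Next, any one interval $I$ occurs in at most $C\kappa^2$ pairs of $\cT$.
Indeed, for these pairs the ranges of summation in \eqref{size-average} are
disjoint, while $\sum_k(\alpha_k+\beta_k)\le2\kappa^2\delta^2$ on $Q_I^{**}$.
Since $\operatorname{Im}w\le4|I'|$, the second bound in \eqref{p-bounds}
shows that all pairs with $|I|>|I'|$ together contribute at most $C\kappa^2$.
The claim follows.

{\em Step 2: removing blocks along the path.} Let $(b_t)$ be a path started at
$w_0$. List the visited pairs as $P_1,P_2,\dots$ in the order of their first
hitting times $\tau_1\le\tau_2\le\cdots$, breaking ties by a fixed rule. We
define finite families $\cJ_i$ of intervals of integers, and put
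$\Psi_i=\sum_{J\in\cJ_i}H_J$. Begin with $\cJ_0=\{\Z\}$. At time $\tau_i$
proceed as follows.
\begin{enumerate}
\item[(a)] If $\Psi_{i-1}(b_{\tau_i})>2\kappa^2\delta^2$, put
$\cJ_i=\emptyset$ and {\em abort} the procedure.
\item[(b)] Otherwise, if $P_i$ conflicts with a previously accepted pair, put
$\cJ_i=\cJ_{i-1}$.
\item[(c)] Otherwise {\em accept} $P_i$. The interval $W_{P_i}$ misses all
blocks removed so far, so it lies in a single $J\in\cJ_{i-1}$. Apply Lemma
\ref{L:excision} at $w=b_{\tau_i}$ and take the lexicographically first block
$[u,v)\subset W_{P_i}$ satisfying its conclusion. Obtain $\cJ_i$ by replacing
$J$ with $J\cap(-\infty,u)$ and $J\cap[v,\infty)$.
\end{enumerate}
Each $\Psi_i$ is known at time $\tau_i$ and is one of finitely many bounded
nonnegative harmonic functions. Optional stopping between consecutive times
gives
\[
 \mathbb E\sum_i(\Psi_{i-1}-\Psi_i)(b_{\tau_i})\le H(w_0)\le\kappa^2\delta^2 .
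\]
The $i$-th term exceeds $2\kappa^2\delta^2$ in case (a), vanishes in case
(b), and is at least $\delta^2/8$ in case (c). Hence the procedure is aborted
with probability at most $1/2$, and the expected number of accepted pairs is
at most $8\kappa^2$.

Every pair treated under (b) or (c) conflicts with a pair accepted no later,
possibly itself. By Step 1 and the strong Markov property, the expected
number of these pairs is at most $C\kappa^4$. By the strong Markov property
at the time of aborting, the other visited pairs contribute at most $V/2$.
Thus $V\le C\kappa^4+V/2$.
\end{proof}

\section{Oscillation of a Schur iterate}\label{S:osc}

We next show that $f_n$ oscillates little in regions where it stays close to
the antiholomorphic function $g_n$. Given a pair $(I',n)$ and $\delta>0$,
call a dyadic interval $I\subset I'$ {\em $\delta$-regular for $(I',n)$} if
$\sigma_n\le\delta^2$ on $Q^*_{I''}$ for every dyadic $I''$ with
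$I\subset I''\subset I'$.

\begin{lemma}\label{L:osc}
\begin{enumerate}
\item If $\sigma_n\le\delta^2$ on $Q_I^*$, then
$d(f_n(w),f_n(w'))\le C\delta$ for all $w,w'$ in
$Q_I'=2I\times[|I|/3,3|I|/2]$.
\item There is an absolute constant $C_2$ with the following property. For
every integer $t\ge1$, the union of the intervals $I$ which are
$\delta$-regular for $(I',n)$ and satisfy
$d(f_n(w_I),f_n(w_{I'}))>C_2t\delta$ has measure at most $2^{-t}|I'|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $X\in\B$ the function
\[
 h_X=d(f_n,X)^2+d(X,g_n)^2-\sigma_n
\]
is harmonic by Lemma \ref{L:geometry}(4). To prove (1), take $X=f_n(w)$. Then
$h_X(w)=0$, and $h_X+\delta^2\ge0$ on $Q_I^*$. Harnack's inequality gives
$d(f_n(w'),X)^2\le h_X(w')+\delta^2\le C\delta^2$.

To prove (2), take $X=f_n(w_{I'})$ and a large constant $A$. Consider the
maximal regular intervals $I$ with $d(f_n(w_I),X)>A\delta$. By (1), applied
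to the parent of $I$, they satisfy $d(f_n(w_I),X)\le(A+C)\delta$. We show
that their total length is at most $|I'|/2$. Repeating the argument inside
each of them then gives (2) with $C_2=A+C$.

Let $\cS$ be a nonempty finite set of these intervals. Let $\Omega$ be the
union of the boxes $Q_{I''}$ over all $I''\subset I'$ which properly contain
a member of $\cS$. Then $\Omega$ is the region over $I'$ between the height
$|I'|$ and the graph of a step function. This function equals $|I|$ on each
interval $I$ of a finite dyadic partition of $I'$, and the partition includes
$\cS$. In particular $\partial\Omega$ has length at most $C|I'|$.

Each such $I''$ is regular, and $r=d(f_n(w_{I''}),X)\le A\delta$. By (1),
both $d(f_n,X)$ and $d(X,g_n)$ differ from $r$ by at most $C\delta$ on
$Q'_{I''}$. So $|h_X-2r^2|\le CA\delta^2$ there. The interior gradient
estimate gives $y|\nabla h_X|\le CA\delta^2$ on $\Omega$. Also
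$h_X\le C\delta^2$ on the top side of $\Omega$. Green's formula for the
harmonic functions $h_X$ and $y$ yields
\[
 \int_{\rm bottom}h_X\,dx\le\int_{\rm top}h_X\,dx
 +\int_{\partial\Omega}y\,|\nabla h_X|\,|dw|\le CA\delta^2|I'| .
\]
On the bottom we have $h_X\ge-\delta^2$ everywhere, and
$h_X\ge(A-C)^2\delta^2-\delta^2$ over the members of $\cS$. Hence
$(A-C)^2\sum_{I\in\cS}|I|\le CA|I'|$. It remains to take $A$ large.
\end{proof}

\section{The maximal inequality}\label{S:proof}

Let $M$ be the Hardy--Littlewood maximal operator, applied to functions on
$\T$ viewed as periodic functions on the line. Theorem \ref{T:main} will
follow from the next estimate.

\begin{theorem}\label{T:distribution}
Let $\omega$ have a finitely supported choice sequence in $\B$, and put
$h=\ell(\omega)$ on $\T$. For every $\lambda>0$ and every integer $q\ge1$,
\begin{equation}\label{distribution}
 m\{\cC\omega>Cq^2\lambda\}\le C\,m\{Mh>\lambda\}
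 +C\sum_{k\ge1}2^{-qk}\,m\{Mh>4^{-k}\lambda\}.
\end{equation}
\end{theorem}

\begin{proof}
Put $\gamma_k=0$ for $k<0$, so that $H(w)=\sP_w[h]$. The isometry $T^{0,n}_x$
takes $0$ to $\omega_n(e^{ix})$ and $f_n(x)$ to $\omega(e^{ix})$. Thus
\begin{equation}\label{C-iterates}
 \cC\omega(e^{ix})=\sup_{n\ge0}\ell(f_n(x)).
\end{equation}
We work on $[0,8)$, which contains one period and is covered by two. Fix
$C_0$ such that $H\le C_0Mh(x)$ on $Q_I^{**}$ whenever $x\in I$. For $k\ge0$
put
\[
 \delta_k=2^{-k}(C_0\lambda)^{1/2},\qquad
 O_k=\{x\in[0,8):Mh(x)>4^{-k}\lambda\}.
\]
Call $I\subset[0,8)$ {\em admissible} if $I\not\subset O_0$. In that case
$H\le\delta_0^2$ on $Q_I^{**}$, and $e(I,n)\le\delta_0$ for all $n$. Note
also that $e(I,n)>\delta_k$ implies $I\subset O_k$.

{\em Step 1: selection.} For $k\ge1$ let $L_k=L(2^k)\le Ck$. There are
finitely many pairs $(I,n)$ of each length with $I$ admissible and
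$e(I,n)>\delta_k$. Run through them in order of decreasing length. Select
$(I,n)$ unless some previously selected $(I',n')$ satisfies
\begin{equation}\label{covered}
 I\subset I',\qquad |n-n'|\le4L_kN_I .
\end{equation}
The selected pairs satisfy the hypotheses of Theorem \ref{T:packing} with
$\delta=\delta_k$ and $\kappa=2^k$. We apply that theorem to each of their
maximal intervals. Let $\cT_k$ be the set of pairs selected at the levels
$1,\dots,k$. Since the sets $O_k$ increase, we obtain
\begin{equation}\label{count}
 \sum_{(I',n')\in\cT_k}|I'|\le C\,16^k|O_k| .
\end{equation}
Moreover, whenever $I$ is admissible and $e(I,n)>\delta_k$, some
$(I',n')\in\cT_k$ satisfies \eqref{covered}.

{\em Step 2: the exceptional set.} For $k\ge1$ and $(I',n')\in\cT_k$, form
the set of Lemma \ref{L:osc}(2) with $\delta=\delta_{k-1}$ and $t=(q+4)k$.
Let $Z$ be the union of all these sets. By \eqref{count},
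$|Z|\le C\sum_{k\ge1}2^{-qk}|O_k|$. In view of \eqref{C-iterates}, it remains
to prove
\begin{equation}\label{goal}
 \ell(f_n(x))\le Cq^2\delta_0^2\qquad
 \text{for }x\in[0,8)\setminus(O_0\cup Z),\ n\in\Z .
\end{equation}

{\em Step 3: division of the scales.} Fix such $x$ and $n$. For $j\ge0$ let
$I_j$ be the dyadic interval of length $2^{-j}$ containing $x$, and put
$w_j=x+i2^{-j}$. Each $I_j$ is admissible, and $w_j,w_{j+1}\in Q_{I_j}$. By
Corollary \ref{C:E}(1) and Lemma \ref{L:osc}(1),
\begin{equation}\label{step}
 d(f_n(w_j),f_n(w_{j+1}))\le C\,e(I_j,n).
\end{equation}
For $k\ge1$ let $r_k$ be the least $j\ge0$ for which some $(I',n')\in\cT_k$
has $I_j\subset I'$ and $|n-n'|\le2^j$. Put $r_k=\infty$ if there is no such
$j$. Let $l_k\le Ck$ be the least integer with $2^{l_k}\ge4L_k+1$. Fix a
large integer $j_*$ and put
\[
 j_0=j_*,\qquad j_k=\min\bigl(j_*,\max(0,r_k-l_k)\bigr)\quad(k\ge1).
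\]
This sequence is nonincreasing. We claim that, for all $k\ge0$,
\begin{equation}\label{small}
 e(I_i,\nu)\le\delta_k\qquad
 \text{whenever }0\le i\le j<j_k\text{ and }|n-\nu|\le2^j .
\end{equation}
For $k=0$ this is admissibility. If it failed for some $k\ge1$, then
\eqref{covered} would give $(I',n')\in\cT_k$ with $I_i\subset I'$ and
\[
 |n-n'|\le2^j+4L_k2^i\le2^{j+l_k}.
\]
Hence $r_k\le j+l_k$, which contradicts $j<j_k$.

{\em Step 4: one range of scales.} We show that, for $k\ge1$,
\begin{equation}\label{range}
 d\bigl(f_n(w_{j_k}),f_n(w_{j_{k-1}})\bigr)\le Cqk\,\delta_{k-1}.
\end{equation}
By \eqref{step} and \eqref{small}, each step from $w_j$ to $w_{j+1}$ with
$j<j_{k-1}$ costs at most $C\delta_{k-1}$. Put $a=j_k+l_k$ and $b=j_{k-1}-1$.
If $a\ge b$, there are at most $l_k+1$ steps and \eqref{range} follows. If
$a<b$, it suffices for the same reason to estimate $d(f_n(w_a),f_n(w_b))$.

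In this case $j_k<j_*$, so $r_k\le a$. Choose $(I',n')\in\cT_k$ with
$I_a\subset I'$ and $|n-n'|\le2^a$. By \eqref{small} at level $k-1$ with
$j=b$, we have $e(I_i,n')\le\delta_{k-1}$ for all $i\le b$. Thus $I_a$ and
$I_b$ are $\delta_{k-1}$-regular for $(I',n')$. Since $x\notin Z$, Lemma
\ref{L:osc} gives
\[
 d(f_{n'}(w_a),f_{n'}(w_b))\le Cqk\,\delta_{k-1}.
\]
Let $U=T^{n,n'}_x$ if $n\le n'$, and $U=(T_x^{n',n})^{-1}$ otherwise. For
$j=a$ and $j=b$ we have $|n-n'|\le2^j$. Hence Corollary \ref{C:E}(1),(3) and
\eqref{small} give
\[
 d\bigl(f_n(w_j),Uf_{n'}(w_j)\bigr)\le C\,e(I_j,n)\le C\delta_{k-1}.
\]
The same isometry $U$ serves at both points, so \eqref{range} follows.

The sequence $j_k$ is eventually equal to some $j_\infty$. For $j<j_\infty$
we have $e(I_j,n)=0$ by \eqref{small}, so the corresponding steps vanish.
Summing \eqref{range} over $k$ gives
$d(f_n(w_0),f_n(w_{j_*}))\le Cq\delta_0$. Finally $\operatorname{Im}w_0=1$,
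so \eqref{alpha-lower} gives $\ell(f_n(w_0))\le CH(w_0)\le C\delta_0^2$.
Letting $j_*\to\infty$ proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\omega$ have finite entropy. Since $\|X\|_2^2\le\ell(X)$, it belongs to
$H^2$ with values in the Hilbert--Schmidt class. By Jensen's inequality its
values in the disk lie in $\B$. With the notation of \eqref{schur}, we have
on $\T$
\[
 \ell(f_1)=d(\omega,\gamma_0)^2
 =\ell(\omega)+\ell(\gamma_0)+2\log|\det(I-\gamma_0^*\omega)| .
\]
The function $\log\det(I-\gamma_0^*\omega)$ is bounded in modulus by
$\|\gamma_0\|_2\|\omega\|_2/(1-\|\gamma_0\|)$, so it is in $H^2$. Its value
at $0$ is $-\ell(\gamma_0)$. Integrating and iterating, we get
\begin{equation}\label{tail}
 \int\ell(f_n)\,dm=\int\ell(\omega)\,dm-\sum_{k<n}\ell(\gamma_k).
\end{equation}
Thus $\sum_k\ell(\gamma_k)\le\int\ell(\omega)\,dm$, with equality when the
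choice sequence is finitely supported.

For such sequences, \eqref{distribution} with $q=3$ and the weak-type bound
for $M$ give statement (2). Apply this to the choice sequence
$\gamma_n,\dots,\gamma_{\nu-1},0,\dots$ and let $\nu\to\infty$. By the
invariance of $d$ we obtain
\[
 m\Bigl\{\sup_{k\ge n}d(\omega_k,\omega_n)^2>\lambda\Bigr\}
 \le\frac C\lambda\sum_{k\ge n}\ell(\gamma_k).
\]
So $\omega_n(\zeta)$ is a $d$-Cauchy sequence for almost every $\zeta$. Its
limit is $\omega(\zeta)$, because the $\omega_n$ are uniformly bounded and
each Taylor coefficient of $\omega_n$ eventually equals that of $\omega$.
This proves (1). Fatou's lemma now gives
\begin{equation}\label{szego}
 \int\ell(\omega)\,dm=\sum_{k\ge0}\ell(\gamma_k).
\end{equation}

By \eqref{tail} and \eqref{szego},
$\int d(\omega_\nu,\omega)^2dm=\int\ell(f_\nu)\,dm\to0$. Hence
$\ell(\omega_\nu)\to\ell(\omega)$ in $L^1$, and
$M\ell(\omega_\nu)\to M\ell(\omega)$ in measure. Also
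$\cC\omega\le\liminf_\nu\cC\omega_\nu$ a.e., by (1). Apply
\eqref{distribution} to $\omega_\nu$ at the level $2\lambda$ and let
$\nu\to\infty$. This gives \eqref{distribution} for $\omega$.

Now $q=3$ gives (2). For (3) take $q>2p$, integrate against
$\lambda^{p-1}d\lambda$, and use the $L^p$ bound for $M$. In the situation of
(4) the first term on the right of \eqref{distribution} vanishes, and the sum
is at most $C2^{-q}$ for every $q$. This gives (4).
\end{proof}

\section{Lifts, orthogonal polynomials and Dirac systems}\label{S:appl}

Consider any commutant lifting problem on separable spaces. We recall the
following from \cite[Sections 7 and 9]{BK}. In \eqref{redheffer}, $s$ is a
Schur-class function with $s(0)=0$. For vectors $g',g''$ in the scale spaces,
$s_1g'$ and $s_2^*g''$ are Poisson integrals of square-integrable functions.
The symbol of the lift with parameter $\omega$, paired with $g'$ and $g''$,
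differs from that of the central lift by
\[
 u_\omega=\bigl\langle(I-\omega s)^{-1}\omega s_1g',\,s_2^*g''\bigr\rangle .
\]

\begin{corollary}\label{C:lifts}
If $\omega$ has finite entropy, then the boundary values satisfy
$u_{\omega_n}\to u_\omega$ almost everywhere on $\T$.
\end{corollary}

\begin{proof}
At almost every $\zeta$ the function $\omega$ has a radial limit in norm with
$\|\omega(\zeta)\|<1$, and $s$ has a contractive strong radial limit. So the
boundary values of $u_\omega$ and $u_{\omega_n}$ are given by the formula
above. By Theorem \ref{T:main}(1),
$(I-\omega_ns)^{-1}\omega_n\to(I-\omega s)^{-1}\omega$ in norm at almost
every $\zeta$.
\end{proof}

\begin{corollary}\label{C:OPUC}
Let $\mu=\mu'\,dm+\mu_{\rm s}$ be a probability measure on $\T$ with
$\log\mu'\in L^1$, and let $\pi_n$ be its orthonormal polynomials. Then
$|\pi_n|^{-2}\to\mu'$ almost everywhere.
\end{corollary}

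\begin{proof}
The Schur function $\omega$ of $\mu$ has finite entropy, and
$\mu'=(1-|\omega|^2)/|1-\zeta\omega|^2$. By the theorems of Geronimus and
Bernstein--Szeg\H{o} \cite{Sim}, the same expression with $\omega_n$ in place
of $\omega$ equals $|\pi_n|^{-2}$. Apply Theorem \ref{T:main}(1).
\end{proof}

Now let $F$ be a square-integrable function on $[0,\infty)$ whose values are
rectangular matrices of any fixed size. For real $x$ let $G(t,x)$ solve
\[
 \partial_tG=G\begin{bmatrix}0&e^{ixt}F(t)\\e^{-ixt}F(t)^*&0\end{bmatrix},
 \qquad G(0,x)=I,\qquad
 G=\begin{bmatrix}*&b\\ *&a\end{bmatrix}.
\]
For scalar $F$, the next estimate is the conjecture of \cite{MTT1} in its
original continuous form.

\begin{theorem}\label{T:Dirac}
With a constant independent of the size of the matrices,
\[
 \Bigl|\Bigl\{x\in\mathbb R:\sup_{t\ge0}\log|\det a(t,x)|>\lambda\Bigr\}\Bigr|
 \le\frac C\lambda\int_0^\infty\|F(t)\|_2^2\,dt\qquad(\lambda>0).
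\]
For almost every $x$ the solution $G(t,x)$ is bounded in $t$, and
$b(t,x)a(t,x)^{-1}$ converges as $t\to\infty$.
\end{theorem}

\begin{proof}
The matrix $G$ is unitary with respect to $\operatorname{diag}(I,-I)$. Hence
$a^*a-b^*b=I$, $\ell(ba^{-1})=2\log|\det a|$ and
$\|G\|\le2\|a\|\le2|\det a|$.

First let $F$ be continuous with compact support. Put
$\gamma_k=\varepsilon F(\varepsilon k)$ and $\zeta=e^{i\varepsilon x}$, with
$\varepsilon>0$ small. Then
\[
 \omega_n(\zeta)=\cR_{\gamma_0}\circ\cR_{\zeta\gamma_1}\circ\cdots\circ
 \cR_{\zeta^{n-1}\gamma_{n-1}}(0).
\]
The map $\cR_\gamma$ has the form
$X\mapsto(G_{11}X+G_{12})(G_{21}X+G_{22})^{-1}$ with
\[
 [G_{ij}]=\begin{bmatrix}D_{\gamma^*}^{-1}&D_{\gamma^*}^{-1}\gamma\\
 D_\gamma^{-1}\gamma^*&D_\gamma^{-1}\end{bmatrix}
 =\begin{bmatrix}I&\gamma\\ \gamma^*&I\end{bmatrix}+O(\|\gamma\|^2).
\]
By the convergence of Euler's method,
$\omega_{\lfloor t/\varepsilon\rfloor}(e^{i\varepsilon x})$ tends to
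$b(t,x)a(t,x)^{-1}$ as $\varepsilon\to0$. Moreover
$dx=2\pi\varepsilon^{-1}dm$ and
$\varepsilon^{-1}\sum_k\ell(\gamma_k)\to\int\|F\|_2^2\,dt$. The estimate now
follows from Theorem \ref{T:main}(2), \eqref{szego} and Fatou's lemma. It
extends to general $F$ by Fatou's lemma again, since $G(t,x)$ depends
continuously on $F\in L^2$ for fixed $t$ and $x$.

Boundedness follows at once. Applying the estimate to the restrictions of $F$
to $[t_0,\infty)$ shows that $ba^{-1}$ is $d$-Cauchy as $t\to\infty$ for
almost every $x$.
\end{proof}

\section{The scalar Nehari problem}\label{S:Nehari}

Let $\varphi$ be a scalar function with $\|\varphi\|_{L^\infty}\le1$ and
$\log(1-|\varphi|^2)\in L^1$. For $n\in\Z$ consider the Nehari problem of
finding all $\psi$ with
\[
 \|\psi\|_{L^\infty}\le1,\qquad
 \widehat\psi(k)=\widehat\varphi(k)\quad\text{for }k<n .
\]
It is indeterminate, since we may add to $\varphi$ the product of $\zeta^n$
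and the outer function with modulus $1-|\varphi|$. Let $\varphi_n$ be its
central solution, that is, the solution which minimizes $\int\ell(\psi)\,dm$
(see \cite{AK}). It is the nonlinear counterpart of the partial sum
$\sum_{k<n}\widehat\varphi(k)\zeta^k$.

\begin{theorem}\label{T:Nehari}
We have $\varphi_n\to\varphi$ almost everywhere as $n\to+\infty$, and
\[
 m\Bigl\{\sup_{n\in\Z}d(\varphi_n,\varphi)^2>\lambda\Bigr\}
 \le\frac C\lambda\int\log\frac1{1-|\varphi|^2}\,dm\qquad(\lambda>0).
\]
\end{theorem}

\begin{proof}
Recall that $(a,b)$ is a {\em $\gamma$-generating pair} if $a,b\in H^\infty$,
$a$ is outer, $b(0)=0$, and $|a|^2+|b|^2=1$ a.e. By the theorem of Adamjan,
Arov and Kre\u{\i}n \cite{AAK} (see also \cite[Section 11]{BK}), there is
such a pair for which the solutions of the problem with $n=0$ are exactly the
functions
\[
 \psi_\omega=-\frac a{\bar a}\,\bar b+\frac{a^2\omega}{1-b\omega}
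 =\frac a{\bar a}\cdot\frac{\omega-\bar b}{1-b\omega},
\]
with $\omega$ in the Schur class. At almost every point of $\T$ the map
$\omega\mapsto\psi_\omega$ is a $d$-isometry. The function $1-b\omega$ is
outer and equals $1$ at the origin. Therefore
\[
 \int\ell(\psi_\omega)\,dm=\int\ell(\omega)\,dm+\int\ell(b)\,dm .
\]
Thus $\varphi=\psi_\omega$ with $\omega$ of finite entropy. Next,
\[
 \psi_\omega-\psi_{\omega'}
 =\frac{a^2(\omega-\omega')}{(1-b\omega)(1-b\omega')} .
\]
So for $n\ge0$ the function $\psi_{\omega'}$ solves the $n$-th problem if and
only if $\omega'$ and $\omega$ have the same first $n$ Taylor coefficients,
that is, the same $\gamma_0,\dots,\gamma_{n-1}$. By \eqref{szego} the unique
minimizer is $\varphi_n=\psi_{\omega_n}$. Hence
$d(\varphi_n,\varphi)=d(\omega_n,\omega)$, and Theorem \ref{T:main} gives
both assertions with the supremum taken over $n\ge0$. To obtain all $n\in\Z$,
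replace $\varphi$ by $\zeta^N\varphi$ and let $N\to\infty$.
\end{proof}

\begin{remark}\label{R:inverse}
We return to the inverse problem of \cite{BK}. Let $(a,b)$ be any
$\gamma$-generating pair. Then $b$ has finite entropy. Let $b_n$ be its
central approximants, and let $a_n$ be outer with $|a_n|^2=1-|b_n|^2$. Since
$1/a_n$ is bounded, $(a_n,b_n)$ parametrizes all solutions of a Nehari
problem \cite{AAK}; it is a {\em Nehari pair}. By Theorem \ref{T:main},
$b_n\to b$ and $|a_n|\to|a|$ almost everywhere, and $\sup_n\log(1/|a_n|)$
belongs to weak $L^1$. This holds whether or not $(a,b)$ is itself a Nehari
pair. Our results therefore give no new criterion for Nehari pairs. They show
that the density conditions of \cite{BK} cannot be detected by almost
everywhere convergence of the approximants $b_n$ and $|a_n|$.
\end{remark}

\end{document}
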